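\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\bar}{\overline}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\hb}{\bar{\mathfrak{h}}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
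\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\KS}{\operatorname{KS}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\holim}{\operatorname{holim}}

\begin{document}

\title{Universality of Kodaira-Spencer algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite dimensional positively graded DGLA over $\bar{\Q}$ is quasi-isomorphic to the Kodaira-Spencer algebra of a smooth projective rational variety. More generally, we realize the quotient of any finitely generated affine dg-scheme over a number field by a reductive group as an open substack of the moduli stack of smooth projective varieties, with the prescribed DGLA at every point.
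\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth projective variety in characteristic zero. The vector fields on the finite intersections of an affine cover form a semicosimplicial Lie algebra, whose homotopy limit is the \emph{Kodaira-Spencer algebra}
\[ \KS_X=\RG(X,\cT_X). \]
This differential graded Lie algebra (DGLA) controls the deformations of $X$; Fiorenza, Manetti and Martinengo \cite{FMM}, refining \cite{hinich}, showed that in a suitable model its Maurer-Cartan equation is exactly the cocycle condition for gluing. The homotopy type of $\KS_X$ contains much more than the Kuranishi space, since it records all the groups $H^i(X,\cT_X)$ with their brackets and Massey products. Many theorems on deformations are proved by showing that this homotopy type is special, for instance formal or abelian. Here we solve the inverse problem: which homotopy types occur?

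The earlier results we know of prescribe only part of the structure. By Vakil's Murphy's law \cite{vakil}, every singularity of finite type over $\ZZ$ occurs in the Kuranishi space of a surface, up to a smooth factor. It follows that $\KS_X$ need not be formal \cite{manetti}; see \cite{MR} for recent formality results. Vakil asked whether the smooth factor can be removed, and the first Kuranishi spaces consisting of a nonreduced point were found by Bauer and Pignatelli \cite{BP}. As for automorphisms, Florence \cite{florence} realized every linear algebraic group. Bragg and Lieblich \cite{BL} realized every Deligne-Mumford gerbe as a residual gerbe, and asked for a natural moduli stack containing all gerbes with affine inertia.

Our input is a dg-algebra $R$ over a number field, free on finitely many generators of nonpositive degree, with a linear action of a reductive group $G$. Put $Z=\Spec H^0(R)$. Each point $z$ of $Z$ has a tangent $L_\infty$-algebra $L_z$, which describes the derived stack $[\Spec R/G]$ near $z$. We construct a family of smooth projective rational varieties $X_z$ over $[Z/G]$ such that \emph{the classifying map is an open immersion into the moduli stack of smooth projective varieties, and}
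\[ \KS_{X_z}\simeq L_z\qquad\text{\emph{for every }} z \]
(Theorem \ref{thm.main}). There is no smooth factor, no extra automorphism and no extra cohomology in any degree. In particular every finite dimensional positively graded DGLA over $\bar\Q$ is a Kodaira-Spencer algebra, up to quasi-isomorphism. We also obtain a complete description of the Kodaira-Spencer algebras of the varieties with $H^0(\cT_X)=H^2(\cO_X)=0$, and positive answers to the two questions above for this moduli stack in characteristic zero.

The proof has three steps. First, we encode any finite system of nested subvarieties, with its DGLA, in a single variety. The principle that a blow-up remembers its centre is classical (see \cite{LS}), and blow-ups of graphs were used to encode maps in \cite{voisin,AZ}. Second, we write $\Spec R$ as the homotopy limit of a cube of nested affine spaces, by a construction of Dold-Kan type (compare \cite{CC}). Third, we make the cube itself rigid. This is the main difficulty, because fixing its coefficients by incidence conditions creates redundant equations, and hence unwanted higher cohomology. Instead we let a solvable discrete group act, in such a way that the unwanted cohomology vanishes for reasons of weight. The model is the Baumslag-Solitar group generated by $x\mapsto x+1$ and $x\mapsto 2x$, which has no cohomology with coefficients in $H^0(\PP^1,\cT_{\PP^1})$.
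\bigskip

Section \ref{sec.prelim} collects the notation and the known results we need. The three steps are prepared in Sections \ref{sec.conf}, \ref{sec.cube} and \ref{sec.group}, and combined in Section \ref{sec.main}. Section \ref{sec.app} contains the applications. Two auxiliary constructions are deferred to the Appendix.
\bigskip

All fields have characteristic zero, and $\K$ denotes an arbitrary one.

\section{Homotopy limits and presentations}\label{sec.prelim}

The homotopy limit of a functor $i\mapsto \g_i$ from a finite poset to DGLAs is the Thom-Whitney totalization of the semicosimplicial DGLA $\prod_{i_0<\dots<i_a}\g_{i_a}$. As a complex, it is naturally quasi-isomorphic to the total complex \cite{FMM}. For a sheaf of Lie algebras $\mathcal L$, we let $\RG(\mathcal L)$ be the totalization of the Godement resolution. Both functors are exact. We use two standard facts.
\begin{enumerate}
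\item[(H1)] Let $f\colon I\to J$ be a map of posets such that $\{i\mid f(i)\le j\}$ is contractible for every $j$. Then $\holim_J\to\holim_I f^*$ is a quasi-isomorphism.
\item[(H2)] On DGLAs in nonnegative degrees, the Deligne groupoid is invariant under quasi-isomorphisms and commutes with homotopy limits. The Deligne groupoid of $\RG(\mathcal L)$ over a local Artin algebra $A$ is the groupoid of $\exp(\mathcal L\otimes\mathfrak m_A)$-torsors \cite{hinich,FMM}.
\end{enumerate}

Let $\g$ be a Lie algebra. A \emph{$\g$-pair} $(\fb,\fb')$ consists of a DGLA $\fb$, a sub-DGLA $\fb'$ and a morphism $\g\to\fb$. Its homotopy fibre product $\g\times^h_{\fb}\fb'$ is the totalization of $\g\times\fb'\rightrightarrows\fb$. As a complex, this is the homotopy fibre of $\g\to\fb/\fb'$. We call a morphism of $\g$-pairs an \emph{equivalence} if it induces a quasi-isomorphism on the quotients $\fb/\fb'$. An equivalence induces a quasi-isomorphism of homotopy fibre products.

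A \emph{presentation} $(R,G)$ over a field $k$ consists of a reductive group $G$, a finite dimensional graded representation $E=E^0\oplus\dots\oplus E^n$, and a $G$-invariant differential $d$ of degree $1$ on the free graded commutative algebra $R=\Sym(E^\vee)$. We write $\g$ for the Lie algebra of $G$ and $Z=\Spec H^0(R)\subset E^0$. Let $z\in Z(\K)$. The bracket of $\g$, together with the Taylor coefficients at $z$ of $d$ and of the vector fields defined by $\g$, gives an $L_\infty$-algebra
\[ L_z=(\g\oplus E[-1])\otimes_k\K, \]
with Chevalley-Eilenberg algebra $C^*(\g,\widehat R_z)$. It is the tangent $L_\infty$-algebra of the derived stack $[\Spec R/G]$, so up to quasi-isomorphism it depends only on the formal neighbourhood of $z$ in this stack \cite{lurie,pridham}. The definition of $L_z$ makes sense for any action of a Lie algebra $\g$ on $R$ by derivations commuting with $d$.

\begin{proposition}[Voronov]\label{prop.voronov}
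Let $\fD$ be the DGLA of derivations of $R\otimes_k\K$, and let $\fD'$ be the sub-DGLA of those vanishing at $z$. Then $L_z\simeq\g\times^h_{\fD}\fD'$.
\end{proposition}

Indeed, the constant vector fields form an abelian complement $E$ of $\fD'$. By \cite[Theorem 2]{voronov}, the higher derived brackets define an $L_\infty$-structure on $\fD\oplus E[-1]$. The inclusion of $\fD'$ in $\fD$ factors through it as a linear quasi-isomorphism followed by a linear surjection, and the pull-back of this surjection to $\g$ is $L_z$.

Let $H=\prod_{i=1}^r\GL(V_i)$, where $r\geq1$ and the $V_i$ are nonzero vector spaces over $\Q$. A representation of $H$ is \emph{polynomial} if it extends to the monoid $M=\prod_i\End(V_i)$. We call a presentation $(R,H)$ over $\Q$ \emph{polynomial} if $E$ is polynomial and $E^0$ has a distinguished direct summand $V_1\oplus\dots\oplus V_r$. In this case $Z^\circ\subset Z$ denotes the open set where the components in $V_1,\dots,V_r$ are all nonzero. The following reduction is proved in the Appendix.

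\begin{lemma}\label{lem.poly}
Let $(R,G)$ be a presentation over a number field. There is a polynomial presentation $(R_1,H)$ such that $[\Spec R/G]$, as a derived stack over $\Q$, is equivalent to an open substack of $[\Spec R_1/H]$ whose truncation is contained in $[Z_1^\circ/H]$.
\end{lemma}

Finally, $\cM$ denotes the stack over $\Q$ of smooth proper families whose geometric fibres are connected projective varieties with $H^2(\cO)=0$. Line bundles on such varieties are unobstructed, so $\cM$ is smoothly covered by open subsets of Hilbert schemes. It is algebraic and locally of finite type.

\section{Configurations of subvarieties}\label{sec.conf}

Let $\Sigma$ be a finite simplicial complex with totally ordered vertices; the empty set counts as a simplex of $\Sigma$. A \emph{configuration} $Y$ indexed by $\Sigma$ consists of a variety $\Pi$ and subvarieties $Y_p\subset\Pi$, one for each vertex, such that $Y_p\subset Y_q$ whenever $p<q$ span an edge. All these varieties are required to be smooth, projective and geometrically rational, so that $\RG(\cO)=\K$ for each of them. A deformation of $Y$ is a deformation of $\Pi$ and of the $Y_p$ inside it which preserves these inclusions.

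For a simplex $\alpha$, let $\cT_\alpha\subset\cT_\Pi$ be the sheaf of vector fields tangent to $Y_p$ for all $p\in\alpha$. Order the simplices by reverse inclusion and put
\[ \fk_\alpha=\RG(\Pi,\cT_\alpha),\qquad \fk(Y)=\holim_\alpha\fk_\alpha. \]
Let $\cN_\emptyset=\cT_\Pi$, and for $\alpha\neq\emptyset$ let $\cN_\alpha$ be the restriction to $Y_{\min\alpha}$ of the normal bundle of $Y_{\max\alpha}$. Alternating sums of the natural maps define a complex of sheaves on $\Pi$, starting in degree zero:
\[ \cN^\bullet(Y):\qquad \cT_\Pi\to\bigoplus_{|\alpha|=1}\cN_\alpha\to\bigoplus_{|\alpha|=2}\cN_\alpha\to\cdots. \]

\begin{lemma}\label{lem.conf}
The Deligne groupoid of $\fk(Y)$ is the groupoid of deformations of $Y$. As a complex, $\fk(Y)\simeq\RG(\Pi,\cN^\bullet(Y))$.
\end{lemma}

\begin{proof}
Deformations of a flag of smooth subvarieties are locally trivial, so the first statement follows from (H2).

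The sheaf $\cT_\alpha$ is resolved by the complex $\bigoplus_{\beta\subset\alpha}\cN_\beta$. To see this near a point, discard the $Y_p$ which miss it, and choose \'etale coordinates such that $Y_p=\{x_i=0,\ i\in J_p\}$ for the other $p\in\alpha$. The complex splits according to the basis $\partial/\partial x_i$. Its $i$-th summand is the Mayer-Vietoris resolution of the ideal of the union of the coordinate subspaces $Y_p$ with $i\in J_p$.

For fixed $\beta$, the term $\RG(\cN_\beta)$ occurs exactly for $\alpha\supset\beta$. These $\alpha$ form a contractible poset, so this term contributes one copy of $\RG(\cN_\beta)$ to the homotopy limit.
\end{proof}

Deleting the vertices with $Y_p=\Pi$ changes neither $\cN^\bullet(Y)$ nor the deformations of $Y$. In the rest of this section we assume that they have been deleted. To turn $Y$ into a single variety we use the following rigid model of $\Sigma$, constructed in the Appendix.

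\begin{lemma}\label{lem.base}
For every $\Sigma$ and every integer $D$ there are a smooth projective rational variety $B$ over $\Q$ and a simple normal crossing divisor $\sum_pB_p$, indexed by the vertices of $\Sigma$, with the following properties over any algebraically closed field.
\begin{enumerate}
\item The intersection $B_\alpha=\bigcap_{p\in\alpha}B_p$ is irreducible and rational if $\alpha\in\Sigma$, and is empty otherwise.
\item $\RG(B,\cT_B(-\log\sum B_p))=0$.
\item The only automorphism of $B$ is the identity.
\item Every morphism from $B$ to a projective variety of dimension at most $D$ is constant.
\end{enumerate}
\end{lemma}

Fix such a $B$ with $D=\dim\Pi$. Let $\pi\colon X(Y)\to\Pi\times B$ be obtained by blowing up the strict transforms of the subvarieties $Y_p\times B_p$, in decreasing order of $p$.

\begin{proposition}\label{prop.blowup}
The variety $X(Y)$ is smooth, projective and geometrically rational. Its construction works in smooth families of configurations and commutes with base change. Moreover:
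\begin{enumerate}
\item the DGLAs $\KS_{X(Y)}$ and $\fk(Y)$ are quasi-isomorphic;
\item the construction is an equivalence from the infinitesimal deformations of $Y$ to those of $X(Y)$;
\item if $\K$ is algebraically closed and $Y'$ is a configuration with the same $\Pi$ and $\Sigma$, then the isomorphisms $X(Y)\to X(Y')$ correspond bijectively to the automorphisms of $\Pi$ carrying each $Y_p$ onto $Y'_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
The centres through a given point of $Y_p\times B_p$ are indexed by a simplex. So we can choose \'etale coordinates on the two factors in which these centres are
\[ Y_q\times B_q=\{b_q=0,\ x_i=0\text{ for }i\in J_q\}, \]
with $J_q$ decreasing in $q$. By induction, after the centres with $q>p$ have been blown up, the strict transform of $Y_p\times B_p$ lies in the chart given by the coordinates of $B$ and by
\[ x_i'=x_i\Big/\prod_{q>p,\ i\in J_q}b_q. \]
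There it is defined by $b_p=0$ and $x'_i=0$ for $i\in J_p$. Hence it is smooth of codimension at least $2$ and maps isomorphically onto $Y_p\times B_p$. The same coordinates exist in families, which proves the first assertions.

(1) Let $\cF$ be the sheaf of vector fields on $\Pi\times B$ tangent to all the $Y_p\times B_p$. We claim that $\mathbf R\pi_*\cT_{X(Y)}=\cF$. For one blow-up along a smooth centre of codimension at least $2$, the derived direct image of the tangent sheaf is the sheaf of fields tangent to the centre. By induction it is then enough to show that the fields on $\Pi\times B$ tangent to the centres with $q>p$ surject onto the normal bundle of the strict transform of $Y_p\times B_p$. This bundle is generated by $\partial/\partial b_p$ and by the fields
\[ \partial/\partial x_i'=\Big(\prod_{q>p,\ i\in J_q}b_q\Big)\,\partial/\partial x_i, \]
which are tangent to those centres. This proves the claim, and so $\KS_{X(Y)}\simeq\RG(\cF)$ as DGLAs.

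The open sets $B^\alpha=B\setminus\bigcup_{p\notin\alpha}B_p$, for $\alpha\in\Sigma$, cover $B$ and satisfy $B^\alpha\cap B^\beta=B^{\alpha\cap\beta}$. Pulling back vector fields from $\Pi$ gives morphisms of DGLAs
\begin{equation}\label{eq.pullback}
\fk(Y)\longrightarrow\holim_\alpha\RG(\Pi\times B^\alpha,\cF)\xleftarrow{\ \sim\ }\RG(\Pi\times B,\cF).
\end{equation}
As a coherent sheaf, $\cF$ is the sum of its parts $\cF_\Pi$ and $\cF_B$ tangent to the two factors. The sheaf $\cF_B$ is the kernel of the surjection
\[ \cO_\Pi\boxtimes\cT_B\to\bigoplus_p\cO_{Y_p}\boxtimes\cN_{B_p/B}, \]
so it has no cohomology, by the K\"unneth formula and Lemma \ref{lem.base}(2). The local argument of Lemma \ref{lem.conf}, applied to the coordinate subspaces $Y_p\times B_p$, resolves $\cF_\Pi$ by the complex $\bigoplus_\beta\cN_\beta\boxtimes\cO_{B_\beta}$. In terms of the two resolutions, (\ref{eq.pullback}) is given by the pull-back maps $\RG(\cN_\beta)\to\RG(\cN_\beta\boxtimes\cO_{B_\beta})$. These are quasi-isomorphisms by Lemma \ref{lem.base}(1).

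(2) The construction is functorial and local on $\Pi$, and over $B^\alpha$ it involves only the flag indexed by $\alpha$. So on torsors of local trivializations it is the extension of structure group along the pull-back of vector fields. This is the functor induced by (\ref{eq.pullback}), which is an equivalence by (H2).

(3) Let $\psi\colon X(Y)\to X(Y')$ be an isomorphism. The general fibre of $X(Y)\to\Pi$ is $B$, and by Lemma \ref{lem.base}(4) it is contracted by the composition of $\psi$ with $X(Y')\to\Pi$. A general point of $B$ gives a section of $X(Y)\to\Pi$, so $\psi$ descends to a morphism $\phi\colon\Pi\to\Pi$. The same holds for $\psi^{-1}$, hence $\phi$ is an automorphism. By Lemma \ref{lem.base}(3), $\psi$ is the identity on the general fibre, so it covers $\phi\times\mathrm{Id}_B$. This map must match the loci $\bigcup Y_p\times B_p$ and $\bigcup Y'_p\times B_p$ over which the blow-ups are not isomorphisms. Looking over a general point of $B_p$, we find $\phi(Y_p)=Y'_p$. Conversely, every such $\phi$ lifts uniquely.
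\end{proof}

\section{A cube of affine spaces}\label{sec.cube}

From now on we fix a polynomial presentation $(R,H)$ and an integer $n\ge1$ such that $E^a=0$ for $a>n$. Let $P$ be the poset of nonempty subsets of $[n]=\{0,\dots,n\}$. For $S\subset[n]$, let $\Lambda_S$ be the exterior algebra on generators $\epsilon_i$, $i\in S$, of degree $-1$, with $d\epsilon_i=1$. It is acyclic when $S\in P$.

The morphisms of graded algebras $R\to\Lambda_{[n]}$ are parametrized by the affine space
\[ F=\bigoplus_{I\subset[n]}E^{|I|}\epsilon_I. \]
For $S\in P$, let $A_S\subset F$ be the closed subscheme parametrizing the morphisms of dg-algebras $R\to\Lambda_S$. Then $A_S\subset A_{S'}$ for $S\subset S'$, and $\bigcap_SA_S=Z$ as schemes.

Order the subsets $I$ first by cardinality and then by the sum of their elements, breaking ties arbitrarily. Decompose each $E^{|I|}\epsilon_I$ into irreducible representations. This gives an ordered decomposition $F=F_1\oplus\dots\oplus F_l$, and we may take $F_i=V_i$ for $i\le r$. Write $x_j$ for the component in $F_j$. Let $J_S$ be the set of indices $j$ coming from a subset $I\not\subset S\setminus\{\max S\}$, and put
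\[ \Phi_S=\{x_j=0\text{ for }j\in J_S\}\subset F. \]
Note that $J_{S'}\subset J_S$ for $S\subset S'$, and that no $J_S$ contains an index $j\le r$.

\begin{lemma}\label{lem.cube}
For every chain $\sigma$ in $P$ there is an $H$-equivariant automorphism $u_\sigma$ of $F$, of the form $x_j\mapsto x_j+f_j(x_1,\dots,x_{j-1})$ with $f_j=0$ for $j\le r$, such that $u_\sigma(\Phi_S)=A_S$ for all $S\in\sigma$.
\end{lemma}

\begin{proof}
Let $i=\max S$. A morphism of graded algebras $\varphi\colon R\to\Lambda_{S\setminus\{i\}}$, with coefficients in any ring, is the reduction modulo $\epsilon_i$ of a unique morphism of dg-algebras $R\to\Lambda_S$, namely
\[ \varphi+\epsilon_i(\varphi d-d\varphi). \]
On a generator of $R$, this formula expresses the coefficient of $\epsilon_I$, for $i\in I\subset S$, through the coefficients of the $\epsilon_{I'}$ with $|I'|<|I|$, or with $I'$ obtained from $I$ by replacing $i$ with a smaller element. Thus $A_S$ is defined by equivariant equations
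\[ x_j=f_{S,j}(x_1,\dots,x_{j-1}),\qquad j\in J_S. \]
Define $u_\sigma^{-1}$ by $x_j\mapsto x_j-f_{S(j),j}$, where $S(j)$ is the largest $S\in\sigma$ with $j\in J_S$, and by $x_j\mapsto x_j$ if there is no such $S$. If $S\in\sigma$ and $j\in J_S$, then $A_S\subset A_{S(j)}$. Hence $u_\sigma^{-1}(A_S)\subset\Phi_S$, and equality holds for dimension reasons.
\end{proof}

Let $P^\sharp$ be the set of chains in $P$ which contain $[n]$, ordered by reverse inclusion. The map $\min\colon P^\sharp\to P$ satisfies the hypothesis of (H1). Indeed, the poset of chains with $\min\sigma\subset S$ is contracted to $\{S,[n]\}$ in three steps: delete the members other than $[n]$ which are not contained in $S$, insert $S$, and delete the proper subsets of $S$.

The next result recovers $L_z$ from the cube. It does not use the group, and we state it for any $R=(\Sym(E^\vee),d)$ over $\K$, with $E$ in degrees $0,\dots,n$, on which a Lie algebra $\g$ acts by derivations commuting with $d$. Let $z\in Z(\K)$. For $\sigma\in P^\sharp$, let $\fv_\sigma$ be the Lie algebra of vector fields on $A_{[n]}$ tangent to $A_S$ for all $S\in\sigma$, and let $\fv'_\sigma$ consist of those vanishing at $z$. By functoriality $\g$ maps to every $\fv_\sigma$.

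\begin{proposition}\label{prop.cube}
The homotopy fibre product of the $\g$-pair $\holim_{P^\sharp}(\fv_\sigma,\fv'_\sigma)$ is quasi-isomorphic to $L_z$.
\end{proposition}

\begin{proof}
Let $\fl_S$ and $\fl'_S$ be the Lie algebras of cocycles of degree zero in $\fD\otimes\Lambda_S$ and $\fD'\otimes\Lambda_S$. The elements of $\fl_S$ are infinitesimal automorphisms of the dg-algebra $R\otimes\Lambda_S$ over $\Lambda_S$, so they act on $A_{S'}$ for every $S'\supset S$. Writing $S=\min\sigma$, we get morphisms of $\g$-pairs, natural in $\sigma$,
\[ (\fv_\sigma,\fv'_\sigma)\longleftarrow(\fl_S,\fl'_S)\longrightarrow\big((\fD\otimes\Lambda_S)^{\ge0},(\fD'\otimes\Lambda_S)^{\ge0}\big). \]
Regard $E=\fD/\fD'$ as a complex. Since $\Lambda_S$ is acyclic,
\[ \fl_S/\fl'_S=Z^0(E\otimes\Lambda_S)=T_zA_S=\fv_\sigma/\fv'_\sigma, \]
and $(E\otimes\Lambda_S)^{\ge0}$ is a resolution of this space. So both morphisms are equivalences.

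Now consider
\[ \holim_{P^\sharp}\big((\fD\otimes\Lambda_S)^{\ge0},(\fD'\otimes\Lambda_S)^{\ge0}\big)\longleftarrow(\fD^{\ge0},\fD'^{\,\ge0})\longrightarrow(\fD,\fD'). \]
The right arrow is an isomorphism on quotients. By (H1), the left arrow is an equivalence if $E\to\holim_{S\in P}(E\otimes\Lambda_S)^{\ge0}$ is a quasi-isomorphism. The functor $(E\otimes\Lambda_S)^{\ge0}/E$ has a finite filtration with pieces $E^a\epsilon_I$, where $0<|I|\le a\le n$, and such a piece is present exactly for $S\supset I$. Its homotopy limit is a shift of the \v{C}ech complex $\bigoplus_{S\supset I}E^a[-|S|]$, which is acyclic because $I\ne[n]$. We conclude by Proposition \ref{prop.voronov}.
\end{proof}

\section{An action of a solvable group}\label{sec.group}

We now place the cube in a projective variety $W$ with an action of a large solvable group. Translations of $F$ do not commute with $H$. To repair this, we let them depend on an auxiliary point of $M$.

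Let the torus $T=\Gm^l$ act on $F$ by scaling the summands. Let $\fn$ be the Lie algebra of vector fields on $F$ generated by the constant fields and by the $T$-homogeneous components of all the $\log u_\sigma$. A cocharacter of $T$ with rapidly increasing positive weights is positive on these generators, and the vector fields of positive weight form a finite dimensional nilpotent Lie algebra. So $N=\exp\fn$ is a unipotent group of triangular automorphisms of $F$, normalized by $H\times T$. As a representation of $H$, the algebra $\fn$ is polynomial, because it is generated by $F$ and by invariant vectors.

Hence $g\cdot\xi$ is defined for $g\in M$ and $\xi\in\fn$, and the group $\cG=(H\times T)\ltimes N$ acts on $M\times F$ by
\[ b(g,x)=(gb^{-1},x),\qquad a(g,x)=(g,ax),\qquad e^{\xi}(g,x)=(g,e^{g\cdot\xi}x), \]
for $b\in H$, $a\in T$ and $\xi\in\fn$. This action commutes with the \emph{left action} $h(g,x)=(hg,hx)$ of $H$. Since $u_\sigma$ is $H$-equivariant, it acts as $\mathrm{Id}_M\times u_\sigma$. Let $C$ be the centre of $H$, let $\bar H=H/C$, and let $\hb$ be the Lie algebra of $\bar H$.

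An element of $\cG$ acts linearly on each pair $(g_i,x_i)$ with $i\le r$. For $j>r$ it acts by
\[ x_j\mapsto a_jx_j+f_j(g,x_1,\dots,x_{j-1}), \]
where the degrees of the $f_j$ are bounded by an integer $c\geq 1$. Introduce scalar coordinates $s_j$ for $j>r$, and let $C\times\Gm^{l-r}$ act as follows. The group $C$ acts by the left action and fixes the $s_j$. The $j$-th factor $\Gm$ acts with weight $1$ on $s_j$ and with weight $c^{j'-j}$ on $x_{j'}$ for $j'\ge j$. Put
\[ W=\big\{(g_i,x_i)\ne0\text{ for }i\le r,\quad (x_j,s_j)\ne0\text{ for }j>r\big\}\big/(C\times\Gm^{l-r}). \]
This is a smooth projective toric variety, a tower of projective bundles over $\prod_i\PP(\End(V_i)\oplus V_i)$. Let $W^\circ$ be the complement of the divisors $D_j=\{s_j=0\}$. Then $W^\circ=\widetilde W/C$, where $\widetilde W\subset M\times F$ is defined by $(g_i,x_i)\neq0$ for $i\le r$. By the choice of $c$, the homogenization of $f_j$ is a polynomial divisible by $s_j$. Hence the commuting actions of $\cG$ and $\bar H$ extend to $W$ and preserve every $D_j$.

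The open subset $\Omega=(H\times F)/C$ is identified with $\bar H\times F$ by $(g,x)\mapsto(g,g^{-1}x)$. In these coordinates $\bar H$ acts by left translations on the first factor. The group $\cG$ acts by right translations on the first factor, through $\cG\to H$, and by its original action on $F$. In particular, unipotent subgroups of $\cG$ act faithfully on $W$.

Let $\bar A_S$ and $\bar\Phi_S$ be the closures in $W$ of the images of $\widetilde W\cap(\{0\}\times A_S)$ and $\widetilde W\cap(\{0\}\times\Phi_S)$. The latter is the toric stratum $\{g=0,\ x_j=0\text{ for }j\in J_S\}$, and $\bar A_S=u_\sigma\bar\Phi_S$ for $S\in\sigma$. So the $\bar A_S$ are smooth, rational and stable under $\bar H$.

Let $\cB=\TT\ltimes U$ be the preimage in $\cG$ of a split Borel subgroup of $H$. Here $\TT$ is the product of $T$ with a maximal torus of $H$, and $U\supset N$ is unipotent, with Lie algebra $\fu$. For a chain $\sigma$ in $P$, let $U_\sigma\subset U$ be the stabilizer of all the $\bar\Phi_S$ with $S\in\sigma$, and put $\cB_\sigma=\TT\ltimes U_\sigma$.

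We recall three facts on the cohomology of algebraic groups \cite{hochschild,jantzen}. For a group with Levi factor $G_0$ and nilpotent radical $\mathfrak r$, the cohomology of a module $\cV$ is computed by the complex $\Hom_{G_0}(\bigwedge^*\mathfrak r,\cV)$. For a $\cG$-module, $H^*(\cG,\cV)=H^*(\cB,\cV)$. Finally, Shapiro's lemma holds for subgroups with affine quotient.

\begin{proposition}\label{prop.algcoh}
\begin{enumerate}
\item For every nonempty chain $\sigma$ and every $q$,
\[ H^*\big(\cB_\sigma,H^q(\bar\Phi_{\min\sigma},\cN_{\bar\Phi_{\max\sigma}/W})\big)=0. \]
\item The group $H^a(\cB,H^q(W,\cT_W))$ is $\hb$ for $a=q=0$, and vanishes otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
We begin with a remark on weights. Suppose that a cocharacter $\mu$ of $\TT$ fixes a smooth subvariety of $W$ pointwise and acts with weight $1$ on its normal bundle. Then the vector fields tangent to this subvariety have $\mu$-weights $\le0$, as one sees from their Taylor expansion in the normal directions.

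(1) Apply the remark to $\bar\Phi_{\max\sigma}$ and to the cocharacter which scales $g$ and the $x_j$ with $j\in J_{\max\sigma}$. The weights of $\bigwedge^*\operatorname{Lie}(U_\sigma)$ are $\le0$, while the coefficient module has weight $1$. So the complex computing the cohomology is zero.

(2) We first replace $W$ by $W^\circ$. The cocharacter $\mu_j$ which scales $s_j$ acts on $W$ as a cocharacter of $T$, and the remark applies to it and to $D_j$. So $\bigwedge^*\fu$ has $\mu_j$-weights $\le0$. The sheaf $\varinjlim\cT_W(\sum a_iD_i)/\cT_W$ is filtered by sheaves $\cT_W(\sum a_iD_i)|_{D_j}$ with $a_j\ge1$, on which $\mu_j$ has positive weights. Thus the kernel and the cokernel of $H^q(W,\cT)\to H^q(W^\circ,\cT)$ have no weight in common with $\bigwedge^*\fu$, and this map is an isomorphism on $\cB$-cohomology.

Next we replace $W^\circ$ by $\Omega$. Call a $\cG$-module \emph{negligible} if its restriction to $H\subset\cG$ contains no nonzero polynomial representation. Such modules have no cohomology, since $\bigwedge^*\fn$ is polynomial. They are stable under subquotients, extensions, and tensor products with duals of polynomial representations. The restriction map
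\[ H^q(\widetilde W,\cO)\to H^q(H\times F,\cO) \]
has negligible kernel and cokernel. For $q=0$ this holds because $\cO(M)$ is the sum of all the polynomial subrepresentations of $\cO(H)$. For $q>0$, every K\"unneth summand of the source involves the top cohomology of some $(\End(V_i)\oplus V_i)\setminus\{0\}$, on which the scalars of $\GL(V_i)$ act with negative weights. The pull-back of $\cT_{W^\circ}$ to $\widetilde W$ is the cokernel of the injection
\[ \cO\otimes\operatorname{Lie}(C)\to\cO\otimes(M\oplus F). \]
Under $H\subset \cG$, the spaces $\operatorname{Lie}(C)$ and $F$ are trivial and $M$ is dual to a polynomial representation. Taking cohomology and then invariants under the left action of $C$, we see that $H^q(W^\circ,\cT)\to H^q(\Omega,\cT)$ has negligible kernel and cokernel.

Finally, $\Omega=\bar H\times F$ is affine and homogeneous under $\cG$. The stabilizer of $(1,0)$ is $(C\times T)\ltimes\exp\fn_0$, where $\fn_0\subset\fn$ consists of the fields vanishing at $0$. By Shapiro's lemma we are left with the complex
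\[ \Hom_{C\times T}\big(\textstyle\bigwedge^*\fn_0,\ \hb\oplus F\big). \]
The homotheties in $T$ have weight $1$ on $F$ and weights $\le0$ on $\fn_0$, so $F$ contributes nothing. The torus acts trivially on $\hb$ and has a cocharacter which is positive on $\fn_0$. So the complex is $\hb$ in degree zero.
\end{proof}

To encode the action in finitely many subvarieties, we pass to a discrete subgroup. Let
\[ W_0=\{g=0,\ x_j=0\text{ for }j>r\}=\prod_i\PP(V_i). \]
The torus $\TT$ fixes $W_0$ pointwise and has nonzero weights on its normal bundle. Moreover $\RG(W_0,\cT_{W_0})=\hb$.

Choose a cocharacter $\lambda$ of $\TT$ which is positive on $\fu$. We also require that it pairs nontrivially with every nonzero weight of $\cN_{W_0/W}$ and of $\Hom(\bigwedge^*\fu,\cV)$, where $\cV$ runs through the finitely many coefficient modules of Proposition \ref{prop.algcoh}. Fix a basis of $\fu$ made of weight vectors, and let $\fu_m$ be its span over $\ZZ[1/m]$. For a sufficiently divisible $m\ge2$, the set $\exp\fu_m$ is a group and contains all the $u_\sigma$. Put
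\[ t=\lambda(m),\qquad \Gamma=\exp(\fu_m)\rtimes\langle t\rangle, \]
and let $\deg\colon\Gamma\to\ZZ$ be the projection onto $\langle t\rangle$. For a chain $\sigma$ in $P$, let $\Gamma_\sigma\subset\Gamma$ be the stabilizer of all the $\bar A_S$ with $S\in\sigma$. Thus $\Gamma_\emptyset=\Gamma$.

\begin{proposition}\label{prop.discrete}
\begin{enumerate}
\item Every $\Gamma_\sigma$ has a finite classifying complex.
\item For $\sigma\ne\emptyset$ and every $q$, we have $H^*\big(\Gamma_\sigma,H^q(\bar A_{\min\sigma},\cN_{\bar A_{\max\sigma}/W})\big)=0$.
\item The group $H^a(\Gamma,H^q(W,\cT_W))$ vanishes unless $q=0$ and $a\le1$, in which case it is $\hb$. The classes in $H^1$ are those of the cocycles $\gamma\mapsto\deg(\gamma)\xi$, for $\xi\in\hb$.
\item Over an algebraically closed field, the centralizer of $\Gamma$ in $\operatorname{Aut}(W)$ is $\bar H$.
\end{enumerate}
\end{proposition}

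\begin{proof}
Let $\fu'$ be the Lie algebra of $U_\sigma$. Conjugation by $u_\sigma$ identifies $\Gamma_\sigma$ with $\Gamma'=\exp(\fu_m\cap\fu')\rtimes\langle t\rangle$. Choose a $\lambda$-homogeneous basis $\xi_i$ of $\fu_m\cap\fu'$ over $\ZZ[1/m]$. The elements $e^{\xi_i}$ generate a lattice $\Gamma'_0$ in $U_\sigma(\mathbb R)$. Conjugation by $t$ raises $e^{\xi_i}$ to the power $m^{a_i}$, where $a_i>0$ is the weight of $\xi_i$, so it maps $\Gamma'_0$ into itself. The union of the groups $t^{-j}\Gamma'_0t^j$ contains every $\exp(\ZZ[1/m]\xi_i)$, and so equals $\exp(\fu_m\cap\fu')$, by descending induction on the weight. Thus $\Gamma'$ is an ascending HNN extension of $\Gamma'_0$. Its classifying space is the mapping torus of a self-map of a compact nilmanifold, which proves (1).

Let $\cV$ be one of the coefficient modules. It is a successive extension of trivial $U_\sigma$-modules, so Nomizu's theorem \cite{nomizu} gives $H^*(\Gamma'_0,\cV)=H^*(\fu',\cV)$. On this space $t$ acts semisimply, and by the choice of $\lambda$ its invariants are the $\TT$-invariants. The Wang sequence of the mapping torus becomes
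\[ 0\to H^{a-1}(\cB_\sigma,\cV)\to H^a(\Gamma',\cV)\to H^a(\cB_\sigma,\cV)\to0, \]
where the first map is the product with $\deg$. So (2) and (3) follow from Proposition \ref{prop.algcoh}.

By (3), the identity component of the centralizer of $\Gamma$ is $\bar H$. Hence an element $\phi$ of the centralizer normalizes $\bar H$. It also commutes with $U$, which is the Zariski closure of $\exp\fu_m$. So $\phi$ preserves the open orbit $\Omega=\bar H\times F$ of $\bar H\times N$, and it permutes the $\bar H$-orbits and the $N$-orbits in $\Omega$. Therefore $\phi=\phi_1\times\phi_2$. The map $\phi_2$ commutes with the translations, so it is a translation. It commutes with $t$, which fixes no nonzero vector of $F\subset\fu$, so it is the identity. After composing with an element of $\bar H$ we may assume $\phi_1(1)=1$. Then $\phi_1$ is a group automorphism. It fixes the image of $t$, which is regular, and the image of $U$ pointwise. So it preserves a pinning of $\bar H$ and fixes the simple roots, and it is the identity.
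\end{proof}

\section{An open immersion of stacks}\label{sec.main}

We first construct a finite connected simplicial complex $K$, with a vertex $v_0$ and a $1$-cocycle $(\gamma_{vw})$ with values in $\Gamma$. It comes with subcomplexes $K_\sigma\ni v_0$, one for each chain $\sigma$ in $P$, with the following properties:
\begin{itemize}
\item $K_\emptyset=K$, and $K_\tau\subset K_\sigma$ for $\tau\supset\sigma$;
\item on $K_\sigma$ the cocycle takes values in $\Gamma_\sigma$, and it makes $K_\sigma$ a classifying space for $\Gamma_\sigma$;
\item $K$ contains a loop $\ell$ made of three edges, with labels $t,1,1$.
\end{itemize}
We proceed by descending induction on $\sigma$. The union of $v_0$ and of the $K_\tau$ with $\tau\supsetneq\sigma$ carries a cocycle with values in $\Gamma_\sigma$. When $\sigma=\emptyset$, we also attach the loop $\ell$ at $v_0$. This complex maps to a finite classifying complex of $\Gamma_\sigma$. We let $K_\sigma$ be the mapping cylinder, triangulated so that the source is a full subcomplex, and extend the cocycle to it.

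Add a top element $\infty$ to $P$, and put $\bar A_\infty=W$ and $K_{\sigma\cup\{\infty\}}=K_\sigma$. Let $\Pi$ be the product of copies of $W$ indexed by the vertices of $K$. For $p\in P\cup\{\infty\}$ and a nonempty simplex $e$ of $K_{\{p\}}$, put
\[ Y_{e,p}=\{(y_v)\in\Pi\mid y_v\in\bar A_p\text{ and }y_v=\gamma_{vw}y_w\text{ for all }v,w\in e\}. \]
This is a product of $\bar A_p$ with copies of $W$. Write $(e,p)\le(e',p')$ if $e\supset e'$ and $p\le p'$; then $Y_{e,p}\subset Y_{e',p'}$. Let $\Sigma_0$ be the simplicial complex whose nonempty simplices are the chains
\[ (e_0,p_0)<\dots<(e_a,p_a)\qquad\text{with}\qquad e_0\in K_{\{p_0,\dots,p_a\}}. \]
In other words $\Sigma_0=\bigcup_\sigma\sd K_\sigma\times\Delta^\sigma$, where $\sd$ denotes barycentric subdivision and $\sigma$ runs through the nonempty chains of $P\cup\{\infty\}$. Extending the order to a total one, we obtain a configuration $Y^0$.

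Let $\Sigma$ be obtained from $\Sigma_0$ by adding a smallest vertex $\circ$, joined by an edge to $(e,\infty)$ for each of the three edges $e$ of $\ell$. Setting
\[ Y_\circ=\{(y_v)\in\Pi\mid y_v=y_w\in W_0\text{ for all }v,w\in\ell\}, \]
we get a configuration $Y$ indexed by $\Sigma$. The diagonal action of $\bar H$ on $\Pi$ preserves all its members.

\begin{proposition}\label{prop.rigid}
The morphism $\hb\to\fk(Y)$ is a quasi-isomorphism. Over an algebraically closed field, the automorphisms of $\Pi$ which preserve every member of $Y$ are the elements of $\bar H$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.conf} we must compute the hypercohomology of $\cN^\bullet(Y)$. We start with $Y^0$.

The normal bundles of $Y_{e,p}$ in $Y_{e,\infty}$ define a subcomplex of $\cN^\bullet(Y^0)$. Filter it by the set $\sigma=\{p_0,\dots,p_a\}$. The piece indexed by $\sigma$ is zero if $\infty\in\sigma$. Otherwise, applying $H^q$ to its terms gives the relative cochain complex of $\sd K_\sigma\times(\Delta^\sigma,\partial\Delta^\sigma)$, with coefficients in the local system $H^q(\bar A_{\min\sigma},\cN_{\bar A_{\max\sigma}/W})$. This is acyclic by Proposition \ref{prop.discrete}(2). So the subcomplex has no hypercohomology.

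In the quotient complex, the sheaf attached to a simplex is the normal bundle of $Y_{e_a,\infty}$, restricted to $Y_{e_0,p_0}$. The simplices with $p_0\ne\infty$ span a subcomplex, which we filter by the two sets $\eta=\{e_0,\dots,e_a\}$ and $\sigma=\{p_0,\dots,p_a\}\setminus\{\infty\}$. Each piece is a fixed sheaf tensored with the relative cochain complex of
\[ (\Delta^\eta,\partial\Delta^\eta)\times(\Delta^{\sigma\cup\{\infty\}},\ \text{the horn at }\infty), \]
and so it is acyclic.

There remain the empty simplex and the simplices with $p_0=\infty$. Put $\cV=H^q(W,\cT_W)$. Applying $H^q$ to the remaining terms gives the complex
\[ \bigoplus_{v\in K}\cV\longrightarrow C^*\Big(\sd K;\ e\mapsto\Big(\bigoplus_{v\in e}\cV\Big)\Big/\cV\Big), \]
where $\cV$ is embedded by the diagonal twisted by the cocycle. The simplices of $K$ containing a given vertex form a contractible poset. Hence $\bigoplus_{v\in K}\cV$ maps quasi-isomorphically to the cochains with coefficients $e\mapsto\bigoplus_{v\in e}\cV$, and the displayed complex computes $H^*(K,\cV)=H^*(\Gamma,\cV)$. By Proposition \ref{prop.discrete}(3), the hypercohomology of $\cN^\bullet(Y^0)$ is $\hb$ in degrees $0$ and $1$, and zero elsewhere.

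The kernel of $\cN^\bullet(Y)\to\cN^\bullet(Y^0)$ lies in degrees $1$ and $2$. It is the pull-back to $Y_\circ$ of the complex
\[ (\cT_W|_{W_0})^{3}/\cT_{W_0}\longrightarrow(\cT_W|_{W_0})^{3}, \]
whose differential is the coboundary of the loop $\ell$ with monodromy $t$. The kernel and the cokernel of $t-1$ on $\cT_W|_{W_0}$ are both $\cT_{W_0}$. So this complex is quasi-isomorphic to $\cT_{W_0}[-2]$, and its hypercohomology is $H^0(\cT_{W_0})=\hb$, in degree $2$. The connecting map evaluates a $1$-cocycle on $\ell$ and restricts the result to $W_0$. It sends the class of $\gamma\mapsto\deg(\gamma)\xi$ to $\pm\xi|_{W_0}$, so it is an isomorphism. This proves the first statement.

Let $\phi$ be an automorphism of $\Pi$ preserving the members of $Y$. The nef cone of $\Pi$ is the product of the nef cones of the factors, which are polyhedral, and $\phi$ permutes its extremal rays. Let $e=\{v,w\}$ be an edge of $K$. The smallest face whose span contains the kernel of $\Pic(\Pi)\to\Pic(Y_{e,\infty})$ is the product of the nef cones of the factors $v$ and $w$, so this face is preserved. Since $K$ is connected and has at least three vertices, $\phi$ preserves the nef cone of each factor. Thus $\phi=\prod_v\phi_v$, and $\phi_v\gamma_{vw}=\gamma_{vw}\phi_w$ for every edge. It follows that $\phi_{v_0}$ commutes with $\Gamma$. By Proposition \ref{prop.discrete}(4) it belongs to $\bar H$, and then all the $\phi_v$ are equal.
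\end{proof}

It remains to add a moving point to the rigid configuration.

\begin{theorem}\label{thm.main}
Let $(R,G)$ be a presentation over a number field $k$, and let $Z=\Spec H^0(R)$. There is a smooth projective family $\mathcal X\to[Z/G]$, with rational geometric fibres, such that:
\begin{enumerate}
\item the classifying morphism $[Z/G]\to\cM$ is an open immersion;
\item for every field $\K\supset k$ and every $z\in Z(\K)$, the Kodaira-Spencer algebra of the fibre $X_z$ is quasi-isomorphic to $L_z$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{lem.poly}, it is enough to construct such a family over $[Z^\circ/H]$, for a polynomial presentation $(R,H)$. The centre $C$ acts freely on $Z^\circ$, so $[Z^\circ/H]=[\bar Z/\bar H]$, where
\[ \bar Z=Z^\circ/C=W^\circ\cap\bigcap_{S\in P}\bar A_S \]
as schemes. Identify a chain $\sigma$ in $P$ with the simplex $\{(v_0,S)\mid S\in\sigma\}$ of $\Sigma$. Enlarge $\Sigma$ by a smallest vertex $*$ and by the simplices $\sigma\cup\{*\}$, for all such chains. For a point $z$ of $\bar Z$, let $Y^z$ be the configuration obtained from $Y$ by adding
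\[ Y_*=\{(y_v)\in\Pi\mid y_{v_0}=z\}. \]
These configurations form a smooth $\bar H$-equivariant family over $\bar Z$. By Proposition \ref{prop.blowup}, the varieties $X_z=X(Y^z)$ form a smooth projective family over $[\bar Z/\bar H]$.

(1) We may work over $\bar\Q$. By Propositions \ref{prop.blowup}(3) and \ref{prop.rigid}, the isomorphisms $X_z\to X_{z'}$ are exactly the elements $h\in\bar H$ with $hz=z'$. So the classifying morphism is fully faithful on $\bar\Q$-points.

By Lemma \ref{lem.conf} and Proposition \ref{prop.rigid}, every deformation of $Y$ over a local Artin algebra $A$ is trivial, with automorphism group $\exp(\hb\otimes\mathfrak m_A)$. The deformations of $Y_*$ in $\Pi$ are the fibres over the $A$-points of $W$ which lift $z$. Such a fibre satisfies the required inclusions if and only if the point lies in $\bar Z$. By Proposition \ref{prop.blowup}(2), the classifying morphism therefore induces an equivalence on the groupoids of infinitesimal deformations of every $\bar\Q$-point. Both stacks are locally of finite type, so the morphism is representable, \'etale and universally injective. Hence it is an open immersion.

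(2) We work over $\K$. Let $\fb=\holim_\alpha\fk_{\alpha\setminus\{*\}}$, where $\alpha$ runs through the simplices of the enlarged complex. The proof of Lemma \ref{lem.conf} shows that $\fk(Y)\to\fb$ is a quasi-isomorphism. So $\hb\to\fb$ is a quasi-isomorphism, and
\[ \KS_{X_z}\simeq\fk(Y^z)\simeq\hb\times^h_{\fb}\fk(Y^z). \]
We now modify the $\hb$-pair $(\fb,\fk(Y^z))$ by equivalences.

The quotient $\fk_{\alpha\setminus\{*\}}/\fk_\alpha$ vanishes unless $*\in\alpha$. So we may restrict the homotopy limit to the simplices $\sigma\cup\{*\}$, where $\sigma$ is a possibly empty chain in $P$. These simplices impose conditions only on the factor $v_0$ of $\Pi$. By the K\"unneth formula, the other factors contribute the same direct factor to both members of the pair, and we may drop it. We obtain the pair
\begin{equation}\label{eq.pair}
\holim_\sigma\big(\RG(W,\cT_\sigma),\RG(W,\cT'_\sigma)\big),
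\end{equation}
where $\cT_\sigma$ now denotes the sheaf of vector fields on $W$ tangent to $\bar A_S$ for $S\in\sigma$, and $\cT'_\sigma$ consists of those vanishing at $z$. The quotient at $\sigma$ is $T_z\bar A_p$, with $p=\min(\sigma\cup\{\infty\})$. The map $\sigma\mapsto p$ to $P\cup\{\infty\}$ satisfies the hypothesis of (H1), by the argument given for $\min\colon P^\sharp\to P$. So does the inclusion $P\subset P\cup\{\infty\}$, because $P$ is contractible. Hence we may restrict (\ref{eq.pair}) to $\sigma\in P^\sharp$.

Lift $z$ to $Z^\circ$, and choose linear forms $\ell_i$ on $V_i\otimes\K$ with $\ell_i(z)=1$. The dg-algebra
\[ R'=(R\otimes\K)[\ell_1^{-1},\dots,\ell_r^{-1}]^C\cong(R\otimes\K)/(\ell_1-1,\dots,\ell_r-1) \]
is again free, and $\hb$ acts on it by derivations. Its spectrum is an open chart around $z$ of the quotient by $C$, so the $L_\infty$-algebra attached to $(R',\hb,z)$ is quasi-isomorphic to $L_z$. The cube $(A'_S)$ of $R'$ consists of an open neighbourhood $A'_{[n]}$ of $z$ in $\bar A_{[n]}$ and of its intersections with the $\bar A_S$. Restrict vector fields to the affine variety $A'_{[n]}$. This does not change the quotients $T_z\bar A_{\min\sigma}$, so our pair is equivalent to the pair of Proposition \ref{prop.cube} for $R'$. Hence $\KS_{X_z}\simeq L_z$.
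\end{proof}

\begin{remark}
The dimension of $X_z$ is very large, and we make no attempt to control it. It cannot be independent of the presentation, since $H^i(X,\cT_X)=0$ for $i>\dim X$.
\end{remark}

\section{Geometric applications}\label{sec.app}

Call an $L_\infty$-algebra \emph{finite} if it is finite dimensional, concentrated in positive degrees, and has finitely many nonzero brackets. Finite $L_\infty$-algebras correspond to presentations with trivial group and with $0\in Z$. Under this correspondence $Z$ is the Maurer-Cartan scheme, and $L_z$ is the twist by the Maurer-Cartan element $z$.

\begin{corollary}\label{cor.dgla}
Let $L$ be a finite $L_\infty$-algebra over $\bar\Q$, for instance a finite dimensional DGLA in positive degrees. Let $G$ be a reductive group, possibly trivial, acting on $L$ by linear automorphisms. Then there is a smooth projective rational variety $X$ over $\bar\Q$ with
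\[ \KS_X\simeq\g\ltimes L,\qquad \operatorname{Aut}(X)\cong G. \]
\end{corollary}

\begin{proof}
All the data are defined over a number field. Apply Theorem \ref{thm.main} at the point $z=0$.
\end{proof}

For example, every finite dimensional positively graded Lie algebra over $\bar\Q$ is isomorphic to $H^*(X,\cT_X)$ for some $X$ with formal Kodaira-Spencer algebra.

Some arithmetic hypothesis is needed, because $\cM$ is locally of finite type over $\Q$; compare the singularity $xy(y-x)(y-\pi x)=0$ discussed in \cite{vakil}. In the absence of vector fields, algebraicity is the only constraint.

\begin{corollary}\label{cor.char}
Let $L$ be a DGLA over an algebraically closed field $\K$, with $H^i(L)=0$ for $i\le0$. The following conditions are equivalent:
\begin{enumerate}
\item $L\simeq\KS_X$ for a smooth projective variety $X$ with $H^2(X,\cO_X)=0$;
\item $L\simeq\KS_X$ for a smooth projective rational variety $X$;
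\item $L$ is quasi-isomorphic to the twist of $\fl\otimes\K$ by a Maurer-Cartan element, for a finite $L_\infty$-algebra $\fl$ over $\bar\Q$.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{thm.main} shows that (3) implies (2), and (2) clearly implies (1). The last implication follows from known results. By Lurie's representability theorem (see \cite{pridhamrep,pridhammod}), $\cM$ is the truncation of the derived algebraic stack of smooth proper families with fibres in $\cM$. This derived stack has perfect cotangent complex, so it is locally of finite presentation, and its tangent DGLA at $X$ is $\KS_X$ \cite{hinichsheaves}. Since $H^0(\cT_X)=0$, it is Deligne-Mumford near $X$. By \cite[Theorem 4.1]{BBJ}, over $\bar\Q$ it has an \'etale chart around $X$ which is the spectrum of a dg-algebra, free on finitely many generators of negative degree over a smooth algebra. After shrinking, the smooth algebra is a global complete intersection. Replacing it by its Koszul resolution, as in the proof of Lemma \ref{lem.poly}, we get a presentation with trivial group. A translation moves a $\bar\Q$-point of $Z$ to the origin.
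\end{proof}

The theorem also has consequences for classical moduli. Recall that a stack has the \emph{resolution property} if every coherent sheaf is a quotient of a vector bundle. Examples are the quasi-projective schemes and their quotients by linearized actions of linear algebraic groups, reductive or not.

\begin{corollary}\label{cor.stacks}
Every quasi-separated algebraic stack of finite type over $\Q$, with affine stabilizers and the resolution property, is isomorphic to an open substack of $\cM$ parametrizing rational varieties.
\end{corollary}

\begin{proof}
By the theorem of Totaro and Gross \cite{totaro,gross}, the stack is the quotient of a quasi-affine scheme by some $G=\GL_N$. Embed this scheme equivariantly as an open subset of a closed subscheme $Z$ of a representation $E^0$. Write $Z$ as the zero scheme of an equivariant map $E^0\to E^1$, and apply Theorem \ref{thm.main} to the Koszul algebra of this map.
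\end{proof}

In particular:
\begin{itemize}
\item Every quasi-projective scheme over a number field is a fine moduli space of smooth projective varieties, and its local rings give their full deformation spaces. So for $\cM$ the smooth factors in Murphy's law can be removed, as asked in \cite{vakil}.
\item Every gerbe with affine inertia of finite type, over a finitely generated field of characteristic zero, is a residual gerbe of $\cM$, as asked in \cite{BL}. Indeed, all coherent sheaves on such a gerbe are locally free. So it is the quotient of a quasi-affine scheme by some $\GL_N$, and it spreads out to a stack as in Corollary \ref{cor.stacks}.
\end{itemize}

\section{Appendix: polynomial presentations and the variety $B$}

\begin{proof}[Proof of Lemma \ref{lem.poly}]
Adding acyclic pairs of trivial representations to $E$, we may assume that every nonzero $E^a$ has a nonzero invariant vector. Consider the following representations of $G$: the nonzero $E^a$, the sum $\g\oplus k$, the sum of $k$ with a faithful representation, and the sum of $k$ with a character. Choose the character so that the product of all their determinants is trivial. Let $V_1,\dots,V_r$ be $\Q$-forms of the underlying vector spaces, and put $H=\prod\GL(V_i)$ and $\delta=\bigotimes\det V_i$. Then $G\subset H_k$.

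Regard $Q=H_k/G$ as a smooth affine scheme over $\Q$ with an action of $H$. Equivariant vector bundles on $Q$ correspond to representations of $G$. The invariant vectors give nowhere vanishing equivariant maps $Q\to V_i$ and $w\colon Q\to\delta$. Choose an equivariant closed embedding of $Q$ in a representation $V'$, having these maps among its components. The normal bundle of $Q$ in $V''=V'\oplus\operatorname{Lie}(H)\oplus\Q$ corresponds to the representation $V'_k\oplus\g\oplus k$ of $G$, which comes from a representation of $H$ over $\Q$.

Since $H$ is reductive, there is therefore an equivariant map $f$ from $V''$ to a representation, whose components vanish on $Q$ and give a basis of its conormal bundle. The zero scheme of $f$ is a disjoint union $Q\sqcup Q'$. Choose an invariant function $\varphi$ equal to $1$ on $Q$ and to $0$ on $Q'$, and a new invariant variable $s$. The Koszul algebra $R_Q$ of $(f,s\varphi-1)$ is then an equivariant resolution of $\cO(Q)$, free on finitely many generators.

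The dg-algebra $R$ corresponds to an $H$-equivariant dg-algebra over $\cO(Q)$ with the same derived quotient stack. Since $E$ extends to $H$, its underlying graded algebra is $\cO(Q)\otimes\Sym(E^\vee)$. We lift its differential to $R_Q\otimes\Sym(E^\vee)$, one degree of generators at a time. This is possible because at each stage the subalgebras generated so far are related by a surjective quasi-isomorphism, along which cocycles lift equivariantly. We obtain a presentation $(R_0,H)$ over $\Q$ of $[\Spec R/G]$. On it the coordinate $w$ and the components in the $V_i$ vanish nowhere.

It remains to make the representations polynomial. Keep $w$ and the coordinates of the distinguished summands $V_i$, and replace every other generator $x$ of degree $-a$ by $w^{c_a}x$, where $0\ll c_0\ll c_1\ll\cdots$. These elements freely generate a subalgebra $R_1\subset R_0$. It is stable under $d$, because $dx$ involves only generators of degree $>-a$. Moreover $R_1[w^{-1}]=R_0[w^{-1}]\simeq R_0$. The representations have been tensored with high powers of $\delta$, so $(R_1,H)$ is polynomial.
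\end{proof}

The construction of $B$ is a variant of Kapranov's description of $\bar{\mathcal M}_{0,n}$ as a blow-up \cite{kapranov}.

\begin{proof}[Proof of Lemma \ref{lem.base}]
Choose $\nu\ge3$ at least equal to the number of vertices of $\Sigma$. Let $\Theta$ be the simplicial complex obtained from a simplex with $\nu$ vertices by attaching a path to each vertex, with pairwise distinct positive lengths. It has no nontrivial automorphisms. Take the paths so long that $\Theta$ has $m+2$ vertices, with $m>2\nu$ and $m>\nu+D$. Identify the vertices with a projective frame of $\PP^m$, and let $\PP_\theta$ be the span of a face $\theta$. Two such spans meet in the span of the common face. Let $B'$ be obtained from $\PP^m$ by blowing up the strict transforms of all the $\PP_\theta$, in order of increasing dimension, and let $E_\theta$ be the exceptional divisors.

We have $\RG(\cT_{B'})=0$. Indeed, this holds after the frame has been blown up. When $\PP_\theta$ has positive dimension, its strict transform is a toric variety, whose boundary is cut out by the $E_{\theta'}$ with $\theta'\subsetneq\theta$. So its normal bundle is a sum of copies of $\cO(1)\otimes\omega$, where $\omega$ is its canonical bundle. By Serre duality this has no cohomology, since $\cO_{\PP_\theta}(-1)$ has none. Thus the later blow-ups do not change $\RG(\cT)$. Each $E_\theta$ is transversal to the later centres, so its normal bundle is pulled back from $\cO(-1)$ on a projective bundle and has no cohomology either.

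Mark the divisors $E_\theta$ for a flag of faces of the large simplex, with one face for each vertex of $\Sigma$. They have normal crossings. All their intersections are nonempty, irreducible and rational, being birational to toric strata. The sheaf of vector fields tangent to the marked divisors has no cohomology.

Now blow up the intersections of marked divisors indexed by the sets which are not simplices of $\Sigma$, in order of decreasing cardinality. Let $B$ be the result, and let $B_p$ be the strict transforms of the marked divisors. Each step removes exactly one simplex from the dual complex of the marked divisors, which gives (1). At each step the logarithmic tangent sheaf pulls back to the sheaf of fields tangent to the marked divisors and to the new exceptional divisor. The normal bundle of the latter has no cohomology, which gives (2).

The map $B\to\PP^m$ is an isomorphism outside $\bigcup\PP_\theta$, which has dimension $\nu-1$. So a general linear subspace of dimension at most $m-\nu$ lifts to $B$. Two general points lie on such a subspace of dimension $m-\nu>D$, and a morphism from it to a projective variety of dimension at most $D$ is constant. This gives (4).

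Let $\phi$ be an automorphism of $B$, let $h$ be the hyperplane class, and let $a,a'\geq1$ be the degrees of the birational maps of $\PP^m$ defined by $\phi$ and $\phi^{-1}$. Restricting to general linear subspaces, we find that the intersection number $(\phi^*h)^ih^{m-i}$ equals $a^i$ for $i\le m-\nu$, and equals $(a')^{m-i}$ for $i\ge\nu$. Comparing $i=\nu$ and $i=\nu+1$ gives $aa'=1$. So $\phi$ is induced by a projective transformation. It permutes the points of the frame, since these are the points whose fibre in $B$ has dimension $m-1$. It also preserves $\bigcup\PP_\theta$, so it induces an automorphism of $\Theta$. Therefore it fixes the frame, and it is the identity. This gives (3).
\end{proof}

\end{document}
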